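# Halfspace range reporting has exponent ⌊(d+1)/3⌋

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best known data structures for halfspace range reporting in $\mathbb R^d$ are governed by the exponent $\lfloor d/2\rfloor$. The best known lower bounds have exponent $\Theta(\sqrt d)$. We show that the correct exponent is $\kappa=\lfloor (d+1)/3\rfloor$. Almost linear space suffices for query time $O(n^{1-1/\kappa+\varepsilon}+k)$, and space $O(n^{\kappa+\varepsilon})$ suffices for query time $O(n^\varepsilon+k)$. Both bounds are optimal on a pointer machine up to factors $n^{O(\varepsilon)}$. As a consequence, the exact Euclidean minimum spanning tree of $n$ points in $\mathbb R^3$ can be computed in time $O(n^{1+\varepsilon})$, improving the bound of roughly $n^{4/3}$ from 1991.

## 1. Introduction

Afshani and Cheng [2] obtained a tight lower bound for linear-space simplex range reporting by treating it as an incidence problem. For simplices, the exponent of the space–time trade-off was already known [9]. For halfspaces, the other application of their bound, the exponent itself has remained open. We determine it by solving the corresponding incidence problem.

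Throughout, $d$ is fixed, $k$ is the output size, and $\varepsilon>0$ is an arbitrary constant. Algorithms use exact real arithmetic.

### Previous results

- **Upper bounds.** Up to factors $n^\varepsilon$, space $S\in[n,n^{\lfloor d/2\rfloor}]$ gives query time $n/S^{1/\lfloor d/2\rfloor}+k$ (Clarkson–Shor [10], Matoušek [17]). Later work, such as [6], improved only lower-order factors. This exponent is still the best known, even for batched emptiness and extreme-point queries; see the recent account in [14].
- **Lower bounds.** Lifting slabs transfers simplex lower bounds in $\mathbb R^j$ to halfspaces in $\mathbb R^{j(j+3)/2}$ [1, 2]. This gives exponent $\Theta(\sqrt d)$. For $d\ge4$ it matches the upper bound only at $d=5$.
- **Proximity.** Agarwal, Edelsbrunner, Schwarzkopf and Welzl [3] compute bichromatic closest pairs and Euclidean minimum spanning trees in expected time $O(n^{2-2/(\lceil d/2\rceil+1)+\varepsilon})$, and $O((n\log n)^{4/3})$ for $d=3$.
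- **Incidences.** A $K_{s,s}$-free containment graph of $n$ points and $n$ halfspaces has $O(n^{2-2/(\lfloor d/2\rfloor+1)})$ edges (Chan–Har-Peled [7]). For $d=4$, the known lower bound is $\Omega(n\log n/\log\log n)$ [15].

### New results

Let $d\ge2$ and $\kappa=\lfloor(d+1)/3\rfloor$. Then $\kappa<\lfloor d/2\rfloor$ for $d=4$ and for every $d\ge6$.

**Theorem 1.** For $n\le S\le n^\kappa$, any $n$ points in $\mathbb R^d$ can be preprocessed deterministically in $O(Sn^\varepsilon)$ time and space so that the points in an open or closed query halfspace can be reported in time
$$O\big(n^{1+\varepsilon}/S^{1/\kappa}+k\big).$$
Emptiness can be decided in time $O(n^{1+\varepsilon}/S^{1/\kappa})$.

**Theorem 2.** Let $d\ge5$. A pointer-machine structure for halfspace range reporting with space $S\ge n$ and query time $O(Q+k)$, where $Q\ge\log n$, satisfies
$$\text{(a)}\ \ S=\Omega\big(n^\kappa/Q^{\kappa(\kappa+1)/2-1}\big),\qquad \text{(b)}\ \ Q=\Omega\big(n^{1-1/\kappa}(n/S)^{\kappa-1}\big).$$

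Thus, up to factors $n^{O(\varepsilon)}$, Theorem 1 is optimal at both ends of the trade-off in every dimension. For $d\le7$ it is optimal along the whole trade-off.

**Corollary 3.** Exact nearest-neighbor queries in $\mathbb R^3$ can be answered in $O(n^\varepsilon)$ time after $O(n^{1+\varepsilon})$ preprocessing. Bichromatic closest pairs and Euclidean minimum spanning trees in $\mathbb R^d$ can be computed deterministically in time
$$O\big(n^{2-2/(\lceil d/3\rceil+1)+\varepsilon}\big).$$
For $d=3$ this is $O(n^{1+\varepsilon})$.

**Corollary 4.** For fixed $s$, a $K_{s,s}$-free containment graph of at most $n$ points and at most $n$ halfspaces in $\mathbb R^d$ has $O(n^{2-2/(\kappa+1)+\varepsilon})$ edges. A convex 4-polytope with $n$ vertices and facets in total has $O(n^{1+\varepsilon})$ faces.

The last statement bounds the *fatness* of 4-polytopes [12] by $O(n^\varepsilon)$. The earlier incidence bounds [7, 11] give $O(n^{1/3})$.

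The constants in our upper bounds come from Ramsey's theorem and are enormous. We do not claim that the middle of the trade-off is optimal for $d\ge8$.

### Outline

The core is a packing theorem (Theorem 6). Suppose that $m$ halfspaces each contain a large constant number of designated points from an $n$-point set, and that each contains few of the designated points of any other. Then $m=O(n^{\kappa+\varepsilon})$.

The reason is a dimension count. For $d=3\kappa+1$, the affine functions form a space of dimension $3\kappa+2$. If $m$ is much larger than $n^\kappa$, then a typical $\kappa$-tuple of designated points is also cut off by another halfspace. This produces sign alternations of length $2\kappa+1$. Such alternations use up $2\kappa+1$ dimensions, and scaling uses one more. The remaining $\kappa$ dimensions allow only about $n^\kappa$ halfspaces.

Section 3 proves this when the same functions witness the alternations for all the halfspaces. Section 4 removes that assumption. Section 5 derives the data structures, and Section 6 proves the lower bounds.

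## 2. Tools and the packing theorem

For the upper bounds we may assume $d=3\kappa+1$, by embedding in a larger space. Let $V$ be the space of affine functions on $\mathbb R^d$, and put
$$D=\dim V=3\kappa+2,\qquad c=D(D+1),\qquad N(h)=\{x:h(x)<0\}.$$
Points are labelled, so different points may have the same position. All measures are finitely supported probability measures. Logarithms are binary.

We use Ramsey's theorem for hypergraphs and the following results.

**Cuttings [8].** Given a measure on hyperplanes in $\mathbb R^e$ and $0<\theta\le1$, one can cover $\mathbb R^e$ by $O(\theta^{-e})$ closed, possibly unbounded, $e$-simplices so that the hyperplanes meeting the interior of any one simplex have measure at most $\theta$. For fixed $\theta$ this takes linear time.

**Partition theorem [16].** For $r\ge2$, any set $B$ of at least $2r$ points in $\mathbb R^\kappa$ can be partitioned into at most $r$ classes, each of size at most $4|B|/r$, so that for every hyperplane only $O(r^{1-1/\kappa})$ classes have points strictly on both sides.

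**Fractional Helly theorem [18].** Consider $m>v$ subsets of $\mathbb R^v$, each defined by a bounded number of polynomial inequalities of bounded degree. If a constant fraction of their $(v+1)$-tuples intersect, then $\Omega(m)$ of the sets have a common point.

**Product Ramsey theorem [13].** Fix $j$ and a number of colors. Color each pair consisting of $j$ rows and $j$ columns of a square array. If the array is large enough, it has a monochromatic square subarray of any prescribed size.

**Lemma 5 (rounding).** Let $\Delta\subset\mathbb R^e$ be a convex polytope defined by $O(1)$ inequalities, let $\mu$ be a measure on affine functions on $\mathbb R^e$, and let $0<\theta\le1$. There is a set $R\subset\Delta$ of size $O(\theta^{-e})$ such that every $x\in\Delta$ is a convex combination of at most $e+1$ points $v\in R$, each satisfying
$$\mu\{y:\ y(v)<0\le y(x)\}\le\theta.$$

We fix such points for each $x$ and call them its *corners*.

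*Proof.* Take a cutting for the zero sets of the functions. Let $R$ consist of the vertices of the polytopes $\Delta\cap\sigma$, over all its simplices $\sigma$. Write $x\in\Delta\cap\sigma$ as a convex combination, with positive coefficients, of at most $e+1$ vertices of $\Delta\cap\sigma$. If $y(v)<0\le y(x)$ for one of these vertices, then $y$ is positive at another. So the zero set of $y$ meets the interior of $\sigma$. ∎

Apply the lemma to the cube $[-1,1]^D\subset V$, with points of $\mathbb R^d$ acting by evaluation. Every $h\in V$ has a positive multiple in the cube. So for each measure $\mu$ on $\mathbb R^d$ there is a set of $O(\theta^{-D})$ functions in which every $h\in V$ has at most $D+1$ corners $v$, with
$$N(h)\subset\bigcup_v N(v),\qquad \mu\big(N(v)\setminus N(h)\big)\le\theta. \tag{1}$$

**Definition.** Let $T>c$. A *$T$-system* consists of a set $P$ of $n$ points, a family $\mathcal H\subset V$ of $m$ *members*, and a $T$-element set $F_h\subset P\cap N(h)$ for each member $h$, such that
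$$|F_h\cap N(h')|\le c\qquad\text{for all distinct }h,h'\in\mathcal H.$$
A *subsystem* is obtained by deleting members, shrinking the sets $F_h$ to a common size greater than $c$, and deleting unused points.

Two of the sets $F_h$ share at most $c$ points, so always $m\le n^{c+1}$.

**Theorem 6 (packing).** For every $a>\kappa$ there is a $T$ such that all $T$-systems satisfy $m=O(n^a)$.

## 3. Alternating systems

List each $F_h$ as $x_{1,h},\dots,x_{T,h}$. This gives an array with rows $s$ and columns $h$. Call the system *alternating* if, for all rows $s_0<\dots<s_{2\kappa}$, there is a single $g\in V$ such that, in every column $h$,
$$g(x_{s_j,h})<0\iff j\text{ is odd}.$$

**Proposition 7.** For every $\xi>0$ there is a $T_*$ such that all alternating $T_*$-systems satisfy $m=O(n^{\kappa+\xi})$.

Call a $t$-system *separated* if there are polytopes $\Delta_1,\dots,\Delta_t$, each defined by at most $4D$ inequalities, and a subspace $L\subset V$ of dimension $2\kappa+1$, such that:

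- row $s$ lies in $\Delta_s$;
- each nonzero $g\in L$ has a zero in at most $c$ of the polytopes.

Proposition 7 follows from the next two lemmas. Steps 1 and 2 of the first proof use the idea of stretched sequences from [5, 20].

**Lemma 8.** For every $t>c$ there is a $T_*$ such that every alternating $T_*$-system with $m\ge T_*$ has a separated $t$-subsystem with $\Omega(m)$ members.

*Proof.* A *certificate* for $t$ chosen rows and some columns consists of functions $\ell_0,\dots,\ell_{2\kappa}\in V$ and positive numbers $b_{j,u}$, for $1\le j\le2\kappa$ and $0\le u\le t$. We require that, in these columns, every entry $x$ of the $u$-th chosen row satisfies
$$\ell_0(x)>0,\qquad D^3b_{j,u-1}\,\ell_{j-1}(x)\le\ell_j(x)\le b_{j,u}\,\ell_{j-1}(x)\quad(1\le j\le2\kappa). \tag{2}$$
A certificate is a point of $\mathbb R^v$, where $v$ depends only on $t$ and $d$.

We first show that, for large $T_*$, any $T_*$ columns include $v+1$ that have a common certificate for some $t$ rows. Order the columns. A *chain* is a sequence of entries whose rows and columns both strictly increase. We apply the product Ramsey theorem a bounded number of times, each time keeping a square subarray large enough for the later steps.

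*Step 1: a common span.* Identify $x$ with $(x,1)\in\mathbb R^D$. Arrange that, for each length up to $D+1$, either all chains or no chains of that length are linearly independent. Let $e$ be the largest length at which they are independent.

Let $E$ be the span of the first $e$ diagonal entries, and delete their rows and columns. All remaining entries lie in $E$. After another Ramsey step and a choice of orientation of $E$, every $e$-chain has positive determinant.

*Step 2: a basis with rapidly growing ratios.* Put $K=D^5$. For $1\le i<e$, write an $(e+2)$-chain as $(U,u,x,x',w,W)$, where $U$ has $i-1$ entries. Define
$$[y,z]=\det(U,y,z,W),\qquad \rho_i=\frac{[u,x']\,[x,w]}{[u,x]\,[x',w]}.$$
Arrange that, for each $i$, the inequality $\rho_i\ge K$ holds for all such chains or for none.

Suppose it holds for none. Fix $U$ and $W$ at the ends of the diagonal, with diagonal entries $y_1,\dots,y_N$ between them. The form $[\cdot,\cdot]$ is a determinant on the two-dimensional quotient of $E$ by the span of $U$ and $W$. It is positive on $(y_p,y_q)$ for $p<q$. Hence $[y_p,y_q]=\omega_p\omega_q(z_q-z_p)$ for some $\omega_p>0$ and $z_1<\dots<z_N$. In these coordinates,
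$$\rho_i=\Big(1+\frac{z_{x'}-z_x}{z_x-z_u}\Big)\Big(1+\frac{z_{x'}-z_x}{z_w-z_{x'}}\Big).$$
Let $2\le p\le N-2$. The quadruples $(1,2,p,p+1)$ and $(p,p+1,N-1,N)$ show that $z_p-z_2$ and $z_{N-1}-z_{p+1}$ are both at most $K(z_{p+1}-z_p)$; when a quadruple has a repeated index, the bound is trivial. So each of these $N-3$ gaps is at least $(z_{N-1}-z_2)/(2K+1)$. This is impossible for $N>2K+4$. Therefore $\rho_i\ge K$ always.

Let $u_1,\dots,u_{e-1}$ be the first diagonal entries and $w_1,\dots,w_{e-1}$ the last. Define
$$f_i(x)=\det(u_1,\dots,u_i,x,w_{i+1},\dots,w_{e-1}),\qquad 0\le i<e,$$
and delete the rows and columns of these entries. Each $f_i$ is positive on all remaining entries. The $f_i$ form a basis of $E^*$, because their values at $u_1,\dots,u_{e-1}$ and one remaining entry form a triangular matrix with positive diagonal. The inequalities $\rho_i\ge K$ give
$$\frac{f_{i'}}{f_i}(x')\ge K\,\frac{f_{i'}}{f_i}(x)\qquad\text{for all }i<i'\text{ and all chains }(x,x'). \tag{3}$$

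*Step 3: using alternation.* Arrange that, for each pair $i<i'$, the inequality
$$\frac{f_{i'}}{f_i}(x_{s',h})\ge D^{-2}\,\frac{f_{i'}}{f_i}(x_{s,h'}) \tag{4}$$
holds either for all choices of $s<s'$ and $h<h'$, or for none.

Take rows $s_0<\dots<s_{2\kappa}$ and a function $g$ that alternates on them. Write $g=\sum\alpha_if_i$ on $E$. At each entry of row $s_j$, some term $\alpha_if_i$ has sign $(-1)^j$ and absolute value at least $1/D$ times that of the largest term. By pigeonhole, there are two columns $h<h'$ in which the same indices $i_0,\dots,i_{2\kappa}$ have this property.

Put $i=i_{j-1}$ and $i'=i_j$. These differ, since $\alpha_i$ and $\alpha_{i'}$ have opposite signs. In both columns, the ratio $|\alpha_{i'}|f_{i'}/(|\alpha_i|f_i)$ is at most $D$ in row $s_{j-1}$ and at least $1/D$ in row $s_j$. By (3), this forces $i<i'$. It also gives one instance of (4), so (4) always holds for this pair.

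Let $\ell_j\in V$ extend $f_{i_j}$, and put $q=\ell_j/\ell_{j-1}$. Let $h^*$ be the last column. For rows $s<s'<s''$ and any columns $h_1,h_2\ne h^*$, inequalities (4) and (3) give
$$q(x_{s'',h_2})\ge D^{-2}q(x_{s',h^*})\ge D^3q(x_{s,h_1}).$$
Delete $h^*$ and every second row. Let $b_{j,u}$ be the maximum of $q$ on the $u$-th remaining row, and take $b_{j,0}$ small. This is the required certificate.

*Step 4: a constant fraction of the columns.* By averaging over sets of $T_*$ columns, there is one choice of $t$ rows for which a constant fraction of all $(v+1)$-tuples of columns have a common certificate. The certificates of one column form a semialgebraic set of bounded complexity. By the fractional Helly theorem, one certificate works for $\Omega(m)$ columns.

Let $\Delta_u$ be the region (2), intersected with a large box and with $\{\ell_0\ge\epsilon_0\}$ for a small $\epsilon_0>0$. All $\ell_j$ are positive on it. Suppose a nontrivial combination $\sum\alpha_j\ell_j$ vanishes at a point of $\Delta_u$. At that point its two largest terms in absolute value, with indices $j<j'$, are nonzero and within a factor $D$ of each other. By (2), the ratio $\ell_{j'}/\ell_j$ grows by a factor of at least $D^3$ from each polytope to the next. So each pair $j<j'$ can occur for only one $u$.

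The combination therefore has a zero in at most $\binom{2\kappa+1}{2}\le c$ polytopes. Since $t>c$, the $\ell_j$ are linearly independent. Let $L$ be their span. ∎

**Lemma 9.** For every $\xi>0$ there is a $t$ such that all separated $t$-systems satisfy $m\le2t\,n^{\kappa+\xi}$.

*Proof.* We choose a large integer $r$, and then $t>\max(2c,2r)$ much larger. Assume $m\ge2$.

For distinct members $h,h'$, we have $h(x_{s,h})<0\le h(x_{s,h'})$ in at least $t-c>c$ rows. Hence no member lies in $L$. Choose a linear form on $V/L$ that is positive on at least half of the members. Keep those members, and scale them so that the form equals $1$ on each. Since $\dim V/L=\kappa+1$, their images $\bar h\in V/L$ lie in an affine space of dimension $\kappa$.

Let $B$ be any set of at least $t$ retained members. Apply the partition theorem to their images. Let $\chi=O(r^{1-1/\kappa})$ be a positive integer bounding the number of classes split by a hyperplane. Choose $h\in B$ uniformly, let $Z$ be its class, and put $X_s=x_{s,h}$. Write $\mathrm H$ for entropy.

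**Claim.** For all but $C(r)$ rows $s$, where $C(r)$ does not depend on $t$,
$$\mathrm H(Z\mid X_s)\le\log\chi+2+\log D.$$

Put $w=\chi+1$. Call a tuple $(h_1,\dots,h_w,h'_1,\dots,h'_w)\in B^{2w}$ *matched* if $h_i$ and $h_i'$ are in the same class for each $i$, and these $w$ classes are distinct. No hyperplane strictly separates the $\bar h_i$ from the $\bar h_i'$, so their convex hulls meet. For each matched tuple we can therefore fix convex coefficients such that
$$g=\sum\alpha_ih_i-\sum\alpha_i'h_i'\in L.$$
Let $W_s$ be the set of matched tuples whose $g$ takes both signs on $\Delta_s$. Each tuple belongs to at most $c$ of the sets $W_s$.

Set $\beta=\frac12(\log r)^{-2\chi}r^{-w}$ and $\eta=\beta/(4w)$. Let $h'$ be an independent copy of $h$. Then
$$\sum_s\Pr[h'(X_s)<0]\le c+t/|B|\le c+1.$$
Discard the at most $(c+1)/\eta$ rows in which this probability exceeds $\eta$.

For a remaining row $s$, apply Lemma 5 to $\Delta_s$, the uniform measure on $B$, and $\theta=\eta$. It gives at most $q=O(\eta^{-d})$ points. Let $v=v(h)$ be a corner of $X_s$ with $h(v)<0$. Then
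$$\mathrm H(v\mid X_s)\le\log D,\qquad \Pr[h'(v)<0]\le2\eta.$$
It suffices to bound the number of rows with $\mathrm H(Z\mid v)>\log\chi+2$. Consider such a row.

Let $u(v)$ be the conditional probability, given $v$, that $Z$ is not one of its $\chi$ most likely values. Then $\mathrm H(Z\mid v)\le1+\log\chi+\mathbb E[u]\log r$, so $\mathbb E[u]>1/\log r$.

Draw $v$, and then draw $h_1,\dots,h_w$ independently from the conditional law of $h$ given $v$. Their classes are distinct with probability at least $\mathbb E[u^\chi]\ge(\log r)^{-\chi}$. Draw an independent copy $v',h_1',\dots,h'_w$. There are at most $r^w$ sequences of classes, so by Cauchy–Schwarz the resulting tuple is matched with probability at least $2\beta$.

The probability that some $h_i(v')$ or some $h_i'(v)$ is negative is at most $4w\eta=\beta$. If the tuple is matched and none of these values is negative, then $g(v)<0<g(v')$. So the tuple lies in $W_s$ with probability at least $\beta$.

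Consequently some pair of values $(v,v')$ satisfies
$$\Pr[v]\,\Pr[v']\,\Pr[W_s\mid v,v']\ge\beta/q^2.$$
Given this pair, the tuple is uniform on a subset of $B^{2w}$ of density $(\Pr[v]\Pr[v'])^w$. Thus $W_s$ has density at least $(\beta/q^2)^w$ in $B^{2w}$. This can happen for at most $c(q^2/\beta)^w$ rows, which proves the claim.

We have $\log(r/4)\le\mathrm H(Z)\le\log r$. By the claim, all but $C(r)$ rows have mutual information $\mathrm I(X_s;Z)\ge\frac1\kappa\log r-O(1)$. Choosing $r$ and then $t$ large gives
$$\frac1t\sum_s\mathrm I(X_s;Z)\ge\frac{\mathrm H(Z)}{\kappa+\xi}.$$

For any nonempty $B$, put $\Phi(B)=\frac1t\sum_s\mathrm H(X_s)$. When $|B|\ge t$, with classes $B_i$, we have
$$\Phi(B)=\frac1t\sum_s\mathrm I(X_s;Z)+\mathbb E\,\Phi(B_Z),\qquad \log|B|=\mathrm H(Z)+\mathbb E\log|B_Z|.$$
Induction on $|B|$ gives $\Phi(B)\ge\log(|B|/t)/(\kappa+\xi)$, the case $|B|\le t$ being trivial. Since $\Phi(B)\le\log n$, the lemma follows. ∎

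## 4. Proof of the packing theorem

Call an exponent $a$ *valid* if, for some $T$, all $T$-systems satisfy $m=O(n^a)$. We first show that a valid exponent yields small dominating sets.

**Lemma 10.** For each valid $a$ there is a $\delta\in(0,1)$ with the following property. Let $\mu$ be a measure on points, let $\Lambda\ge1$, and let $G\subset V$ be finite and nonempty. For each $g\in G$, let $\pi_g\le\Lambda\mu$ be a probability measure supported in $N(g)$. Then there is a set $G'\subset G$ of size $O(\Lambda^a\log(2|G|))$ such that every $g\in G$ has some $g'\in G'$ with $\pi_g(N(g'))>\delta$.

*Proof.* Say that $g'$ *dominates* $g$ if $\pi_g(N(g'))>\delta$. Suppose that no element of $G_0\subset G$ dominates another. We show that $|G_0|=O(\Lambda^a)$.

Let $T$ witness that $a$ is valid. Draw an infinite sequence of independent points from $\mu$, with distinct labels. Each $g\in G_0$ accepts a drawn point $p$ with probability $\pi_g(p)/(\Lambda\mu(p))$. Let $F_g$ be the first $T$ points it accepts. These are independent with law $\pi_g$. The expected waiting time is $T\Lambda$, so with probability at least $3/4$ they are among the first $\lceil4T\Lambda\rceil$ draws.

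Apply (1) to $\pi_g$ with $\theta=\delta$. Every corner $v$ of every other element of $G_0$ has $\pi_g(N(v))\le2\delta$. If such an element is negative at more than $c=D(D+1)$ points of $F_g$, then one of its corners is negative at $D+1$ of them. The probability that this happens for any corner is at most
$$O(\delta^{-D})\,(2\delta T)^{D+1},$$
which is below $1/4$ for small $\delta$.

So for some outcome, at least half of $G_0$ forms a $T$-system on $\lceil4T\Lambda\rceil$ points. Hence $|G_0|\le\alpha$ for some $\alpha=O(\Lambda^a)$.

Every element dominates itself. By Turán's theorem, every subset of $G$ therefore contains an element that dominates at least a $1/(2\alpha)$ fraction of that subset. Choose $G'$ greedily. ∎

Let $\lambda\le c+1$ be the infimum of the valid exponents. **Suppose for contradiction that $\lambda>\kappa$.** Put $\xi=(\lambda-\kappa)/4$, take $T_*$ from Proposition 7, and fix $\gamma>0$ with
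$$2D\gamma\binom{T_*}{2\kappa+1}\le\min(1,\xi/2). \tag{5}$$

For a system, let $\sigma$ be the number of $\kappa$-element sets contained in some $F_h$. The next lemma shrinks a system by a fixed power while almost preserving $m/\sigma$. This cannot go on for long when $m/\sigma$ is large.

**Lemma 11.** Let $0<\epsilon\le\gamma/6$, $a=\lambda+\epsilon$ and $T'>c$. There is a $T$ such that every $T$-system with $n$ sufficiently large and $m\ge n^{\kappa+2\xi}$ has a $T'$-subsystem with
$$n'\le n^{1-\gamma/(2c+4)},\qquad \frac{m'}{(n')^a}\ge n^{-3\epsilon}\frac m{n^a},\qquad \frac{m'}{\sigma'}\ge n^{-3\epsilon}\frac m\sigma.$$

*Proof.* Take $\delta$ from Lemma 10 for the valid exponent $a$. Put $\beta=\delta/16$ and $I=\lceil1/\epsilon\rceil$. Set $T_I=c+1$, and choose $T_{I-1},\dots,T_0$ in turn so that:

- $T_i\ge8T_{i+1}/\delta$;
- every red–blue coloring of the $(2\kappa+1)$-subsets of a set of size at least $T_i/2$ has a red clique of size $T_*$ or a blue clique of size $T'+(T'+1)T_{i+1}$.

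Let $T=(D+1)T_0$. All these numbers are independent of $n$.

*Step 1: a nearly minimal set of coarse halfspaces.* Call $g\in V$ *admissible* if $|F_h\cap N(g)|>c$ for at most $2mn^{-\gamma}$ members $h$. Say that $g$ *$i$-serves* $h$ if $|F_h\cap N(g)|\ge T_i$. Let $M_i$ be the least number of admissible functions that together $i$-serve at least $\beta^im$ members.

Apply (1) with $\theta=n^{-\gamma}/T$ to the law of a random point of a random $F_h$. If $v$ is a corner of a member $h$, then at most $mn^{-\gamma}$ sets $F_{h'}$ meet $N(v)\setminus N(h)$. Since $mn^{-\gamma}\ge1$, the corner $v$ is admissible. Each member is $0$-served by one of its corners. Thus, for large $n$,
$$n^{\gamma-\epsilon}\le\tfrac12\beta^In^\gamma\le M_I\le\dots\le M_0\le n^{2D\gamma}\le n.$$
Some $i<I$ therefore has $M_{i+1}\ge n^{-\epsilon}M_i$. Fix it and put $M=M_i$. We will use this choice twice, in the following form:

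> $(*)$ Fewer than $Mn^{-\epsilon}$ admissible functions cannot $(i+1)$-serve $\beta^{i+1}m$ members.

Let $G$ attain $M$, and let $\mathcal H_1$ be the set of members that it $i$-serves. Then $|\mathcal H_1|\ge\beta^im$. Partition $\mathcal H_1$ into classes $\mathcal H_g$, for $g\in G$, so that $g$ $i$-serves every member of $\mathcal H_g$. For $h\in\mathcal H_g$, fix a set $E_h\subset F_h\cap N(g)$ of size $T_i$.

*Step 2: the classes use few points.* Put $\Lambda=(Mn^{-2\epsilon})^{1/a}$. Since $a\le c+2$, we have $\Lambda\ge n^{\gamma/(2c+4)}$. For a nonempty class, let $\pi_g$ be the law of a random point of $E_h$, for a random $h\in\mathcal H_g$. Put
$$A_g=\{p:\pi_g(p)>\Lambda/n\},\qquad\text{so that}\quad |A_g|\le n/\Lambda.$$
Call the class *diffuse* if $\pi_g(A_g)\le3/4$.

For a diffuse class, $\pi_g$ conditioned on $P\setminus A_g$ is at most $4\Lambda$ times the uniform measure on $P$. By Lemma 10, there are $O(Mn^{-2\epsilon}\log n)$ functions of $G$ such that each diffuse class has one of them, $g'$, with $\pi_g(N(g'))>\delta/4$. For at least a $\delta/8$ fraction of the members $h$ of that class, $N(g')$ then contains at least $\delta T_i/8\ge T_{i+1}$ points of $E_h$. By $(*)$, the diffuse classes contain fewer than
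$$(8/\delta)\beta^{i+1}m\le|\mathcal H_1|/2$$
members.

In a class that is not diffuse, Markov's inequality shows that at least half of the members satisfy
$$|E_h\cap A_g|\ge T_i/2. \tag{6}$$
So at least $|\mathcal H_1|/4$ members satisfy (6).

*Step 3: few members are served many times.* Call a member *popular* if at least $n^{2\epsilon}$ functions of $G$ $(i+1)$-serve it. A greedy choice of $O(Mn^{-2\epsilon}\log n)$ functions $(i+1)$-serves all popular members. By $(*)$, there are fewer than $\beta^{i+1}m\le|\mathcal H_1|/16$ of them.

*Step 4: few members alternate.* Order $P$ arbitrarily. Color a set $p_0<\dots<p_{2\kappa}$ red if some $g\in G$ is negative at exactly those $p_j$ with $j$ odd. Otherwise color it blue.

Consider the members for which $F_h$ contains a red clique of size $T_*$. List one such clique in order, and record a witness in $G$ for each set of $2\kappa+1$ positions. Members with the same record form an alternating $T_*$-system. By Proposition 7 and (5), the number of these members is at most
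$$M^{\binom{T_*}{2\kappa+1}}\cdot O(n^{\kappa+\xi})=O(n^{\kappa+3\xi/2})=o(m).$$

Keep the members that satisfy (6), are not popular, and have no red clique of size $T_*$. At least $|\mathcal H_1|/8=\Omega(m)$ members remain.

For a kept member $h\in\mathcal H_g$, the set $E_h\cap A_g$ contains a blue clique $Y$ of size $T'+(T'+1)T_{i+1}$. Choose a $T'$-element set $F_h'\subset Y$ that leaves $T_{i+1}$ points of $Y$ in each of its $T'+1$ gaps, including the two end gaps.

Suppose a $\kappa$-element set $X\subset F'_h$ lies in $N(g')$ for some $g'\in G$. The set $X$ cuts $Y\setminus X$ into $\kappa+1$ intervals. If each interval had a point outside $N(g')$, then $Y$ would have a red subset. So $N(g')$ contains a whole interval, and $g'$ $(i+1)$-serves $h$. Since $h$ is not popular, $X$ lies in $N(g')$ for fewer than $n^{2\epsilon}$ functions $g'\in G$.

*Step 5: choosing a class.* The kept members of $\mathcal H_g$, with the sets $F_h'$, form a $T'$-system on $A_g\subset N(g)$. Let $m_g$ and $\sigma_g$ be its parameters. Step 4 gives
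$$\sum_g m_g=\Omega(m),\qquad \sum_g\sigma_g\le n^{2\epsilon}\sigma.$$
Discard the classes whose $m_g$ is below half the average. This removes at most half of the kept members. Some remaining class therefore has both
$$m_g=\Omega(m/M)\qquad\text{and}\qquad m_g/\sigma_g=\Omega(n^{-2\epsilon}m/\sigma).$$
Its ground set satisfies $|A_g|\le n/\Lambda$, and hence $|A_g|^a\le n^{a+2\epsilon}/M$. All three conclusions follow for large $n$. ∎

*Proof of Theorem 6.* Put $\omega=\xi/(c+1)\le1$. Choose $J$ with $(1-\gamma/(2c+4))^J<\omega$. Then choose $0<\epsilon\le\gamma/6$ with $(3J+2)\epsilon\le\omega\xi$, and put $a=\lambda+\epsilon$. Finally, choose $T$ large enough for $J$ successive applications of Lemma 11.

Since $\lambda-\epsilon$ is not valid, there are $T$-systems with arbitrarily large $n$ and $m\ge n^{\lambda-\epsilon}$. Start with one of them, and note that $\sigma\le n^\kappa$. After $j\le J$ applications,
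$$m_j\ge m_j/\sigma_j\ge n^{4\xi-(3j+1)\epsilon}\ge n^\xi.$$
Since $m_j\le n_j^{c+1}$, this gives $n_j\ge n^\omega$. Consequently
$$m_j\ge n^{-(3j+2)\epsilon}\,n_j^a\ge n_j^{\lambda-\xi}\ge n_j^{\kappa+2\xi}.$$
So the hypotheses of Lemma 11 hold at each of the $J$ steps. But its first conclusion then gives $n_J<n^\omega$, a contradiction. Hence $\lambda\le\kappa$. ∎

## 5. The data structure

Fix a rational $a>\kappa$. By Theorem 6, Lemma 10 now applies to every exponent above $\kappa$.

**Lemma 12 (covers).** Fix $b\ge1$, and let $r$ be sufficiently large. Let $\mu$ be a measure on a finite point set $P$. Let $G$ consist of at most $r^b$ functions, each with $\mu(N(g))\le1/r$. Then there are $O(\log r)$ families $\mathcal A_i$ of subsets of $P$, and numbers $r_i\in[r,r^b]$, such that:

- $|\mathcal A_i|\le r_i^a$, and every $A\in\mathcal A_i$ has $\mu(A)\le1/r_i$;
- for each $g\in G$, the set $P\cap N(g)$ is covered using at most one set from each family.

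*Proof.* Merge points that lie in the same sets $N(g)$. This leaves $O(|G|^d)=r^{O(1)}$ points. Let $U$ be any nonempty set of pairs $(g,p)$ with $g(p)<0$. It suffices to find one family, and assign at most one of its sets to each $g$, so as to cover a constant fraction of $U$. Repeating this $O(\log r)$ times covers all pairs.

We maintain sets $G_j\subset G$ and $U_j\subset U$, and a map $\phi_j:G\to G_j$, such that $p\in N(\phi_j(g))$ for all $(g,p)\in U_j$. Start with $G$, $U$ and the identity.

If $|G_j|\le r^a$, use the sets $P\cap N(g')$ for $g'\in G_j$, with $r_i=r$. They cover $U_j$.

Otherwise put $\Lambda=|G_j|^{1/a}$. Group the pairs of $U_j$ into fibers according to $g'=\phi_j(g)$. Let $\pi_{g'}$ be the law of $p$ for a random pair in the fiber, and put
$$A_{g'}=\{p:\pi_{g'}(p)>\Lambda\mu(p)\}.$$
Then $\mu(A_{g'})\le1/\Lambda$. If assigning $A_{\phi_j(g)}$ to $g$ covers a quarter of $U_j$, use these sets with $r_i=\Lambda$.

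If it does not, the fibers with $\pi_{g'}(A_{g'})<1/2$ contain at least half of $U_j$. Conditioned on the complement of $A_{g'}$, their measures are at most $2\Lambda\mu$. Apply Lemma 10 with an exponent $a'\in(\kappa,a)$, and map each of these $g'$ to a function that dominates it. This gives the next stage, with
$$|G_{j+1}|=O\big(|G_j|^{a'/a}\log|G_j|\big)\le|G_j|^{1-\zeta},\qquad |U_{j+1}|\ge\delta|U_j|/4,$$
for a constant $\zeta>0$. Since $|G|\le r^b$, the process stops after a bounded number of stages. ∎

**Lemma 13 (splitting).** Let $r$ be a large constant, and let $|P|=n\ge n_0(r)$. Let $G$ consist of at most $r^{2D+1}$ functions, each with $|P\cap N(g)|\le n/r^2$. In $O(n)$ time one can construct $O_r(1)$ subsets of $P$, called *children*, each of size at most $n/r$, and for each $g\in G$ a list $C(g)$ of children covering $P\cap N(g)$. For some $\Gamma=O(\log^2r)$, we may require whichever of the following we choose.

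- **Type I.** $\sum_A(|A|/n)^a\le\Gamma$, summed over all children, and $|C(g)|\le\Gamma$ for every $g$.
- **Type II.** Each point lies in at most $\Gamma$ children, and $\sum_{A\in C(g)}(|A|/n)^{1-1/a}\le\Gamma$ for every $g$.

*Proof.* Type I is Lemma 12 with the uniform measure.

For type II we dualize. Discard the zero function, and choose a point $o$ at which no $g\in G$ vanishes. Scale so that $g(o)=\pm1$, and treat the two signs separately. The functions are then points of a $d$-dimensional affine space, on which each $p\in P$ acts as an affine function.

Let $G'$ be the set of functions that do not yet have a list. Let $P_0$ be the set of points at which more than $|G'|/r$ of them are negative. Then $|P_0|\le n/r$, and we make $P_0$ a child.

The other points have $r^{O(1)}$ sign patterns on $G'$. Apply Lemma 12 with the roles exchanged and the uniform measure on $G'$. It gives $O(\log r)$ families of subsets of $G'$. It assigns to each point $p$ at most one set $B_i(p)$ from the $i$-th family, and these sets cover $\{g\in G':g(p)<0\}$.

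For each $i$, group the points by the label $B_i(p)$. Cut the groups into at most $3r_i^a$ pieces in total, each of size at most $n/r_i^a$. Make these pieces children. The proposed list for $g\in G'$ consists of $P_0$ and the pieces whose label contains $g$. It covers $P\cap N(g)$. The average of $\sum(|A|/n)^{1-1/a}$ over the proposed lists is at most
$$1+\sum_i3r_i^a\cdot r_i^{-1}\cdot r_i^{-(a-1)}=O(\log r).$$
Accept the lists whose sum is at most twice this bound. This serves at least half of $G'$. Repeat on the rest. There are $O(\log r)$ rounds, and each round puts a point in $O(\log r)$ children.

In both types, merging equivalent points leaves instances of Lemma 12 of constant size. These can be solved by exhaustive search, so the total time is $O(n)$. ∎

### Proof of Theorem 1

Take $\kappa<a\le\kappa+\varepsilon$. Choose $r$ so large that $(D+1)\Gamma\le r^\varepsilon$. Choose $z\in[1,n]$ with $nz^{\kappa-1}=S$. We prove the bounds with $n^{O(\varepsilon)}$ in place of $n^\varepsilon$, which suffices.

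**The tree.** Each node $\nu$ has a set $P_\nu$ of $n_\nu$ points, and the root has $P$. A node with $n_\nu<n_0(r)$ is a leaf.

At any other node, apply (1) to the uniform measure on $P_\nu$ with $\theta=1/(2r^2)$. Let $G$ consist of those of the resulting $O(r^{2D})$ functions that are negative at no more than $n_\nu/r^2$ points. Create children by Lemma 13, using type II if $n_\nu>z$ and type I otherwise. The depth is at most $\log_rn$, so a factor $(D+1)\Gamma$ per level accumulates to at most $n^\varepsilon$.

**Queries.** Given $h$, find its corners at the current node. This uses the signs of $O(1)$ fixed linear forms in $h$. If some corner is not in $G$, then (1) gives
$$|P_\nu\cap N(h)|>n_\nu/(2r^2).$$
In that case call the node *rich* and stop there. Otherwise visit the children in the lists $C(g)$ of the corners.

Call rich nodes and visited leaves *terminal*. Their point sets cover $P\cap N(h)$. The halfspace contains a point exactly when some node is rich or some visited leaf has a point in it. For a closed halfspace $\{h\le0\}$, subtract a symbolic positive infinitesimal from $h$.

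**Size and search time.** First consider nodes all of whose proper ancestors have type II. At each depth their total size is at most $n^{1+\varepsilon}$, and the visited ones satisfy
$$\sum n_\nu^{1-1/a}\le n^{1-1/a+\varepsilon}.$$
So at each depth the query visits at most $n^\varepsilon(n/z)^{1-1/a}$ nodes of size greater than $z$. Each has $O(1)$ children.

Next consider a subtree whose root has size $n'\le z$. At each depth its total size is at most $n^\varepsilon(n')^a\le n^\varepsilon z^{a-1}n'$, and the query visits at most $n^\varepsilon$ of its nodes.

The total size and construction time are therefore $O(n^{1+O(\varepsilon)}z^{\kappa-1})=O(Sn^{O(\varepsilon)})$. The number of visited nodes is
$$O\big(n^{O(\varepsilon)}(n/z)^{1-1/\kappa}\big)=O\big(n^{1+O(\varepsilon)}/S^{1/\kappa}\big).$$
This proves the bound for emptiness.

**Reporting without duplicates.** Imagine routing each point of $P\cap N(h)$ down from the root, always to the first visited child that contains it. Each such point reaches exactly one terminal node. Whether $p\in P_\nu$ reaches $\nu$ depends only on the sign of $h(p)$ and on the $O(\log n)$ linear tests stored at the ancestors of $\nu$.

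Divide each $P_\nu$ into groups of size $w=\lceil n^{2\varepsilon}\rceil$, with at most one smaller group. For one group, the relevant tests form an arrangement of $O(w+\log n)$ hyperplanes in $V$. Build a point-location structure for it, with polynomial size and logarithmic query time [8]. At each face, store the list of points of the group that reach $\nu$. This multiplies space and preprocessing time by $n^{O(\varepsilon)}$.

A terminal node now costs $O((1+n_\nu/w)\log n)$ plus its share of the output. A point lies in at most $(D+1)\Gamma$ visited children of any node, and hence in at most $n^\varepsilon$ terminal nodes. The rich nodes therefore have total size $O(kn^\varepsilon)$, so their terms $(n_\nu/w)\log n$ sum to $O(k)$. Leaves have constant size. This proves the bound for reporting. ∎

### Proof of Corollary 3

Lift $p$ to $(p,|p|^2)\in\mathbb R^{d+1}$. A nearest-neighbor query becomes the minimization of an affine function $h$ over the lifted points. The exponent in $\mathbb R^{d+1}$ is $\kappa'=\lceil d/3\rceil$.

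We use parametric search, as in [4]. Simulate the emptiness query for $h-\tau$, where $\tau$ is the unknown minimum. Each test that depends on $\tau$ compares it with a known number. One open and one closed emptiness query decide such a comparison. All tests at one depth of the tree can be decided together by binary search. The answer to the simulated query changes at $\tau$, so some comparison returns equality and reveals $\tau$.

To find a minimizing point, descend a balanced binary tree on the points, with an emptiness structure at each node. The total overhead is polylogarithmic. For $d=3$ we have $\kappa'=1$, which proves the first statement.

With $S=n^{2\kappa'/(\kappa'+1)}$, preprocessing and $n$ queries take time $O(Sn^\varepsilon)$. This solves the bichromatic closest pair problem. By [3], a Euclidean minimum spanning tree can be computed within a factor $O(\log^dn)$ of that time. ∎

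### Proof of Corollary 4

Build the tree with threshold $z=n^{1/(\kappa+1)}$ and run all the halfspaces through it. Let $m_\nu$ be the number for which $\nu$ is terminal.

If $n_\nu$ exceeds a suitable constant, each of these halfspaces contains a constant fraction of the $s$-subsets of $P_\nu$. Since there is no $K_{s,s}$, this forces $m_\nu=O(1)$. So every node accounts for $O(n_\nu+m_\nu)$ containments. Both $\sum n_\nu$ and $\sum m_\nu$ are $O(n^{2\kappa/(\kappa+1)+O(\varepsilon)})$.

For a 4-polytope, take its vertices and the closed outer halfspaces of its facets. Three facets meet in a face of dimension at most one, so there is no $K_{3,3}$. Hence there are $O(n^{1+\varepsilon})$ vertex–facet incidences. By Euler's formula, the number of faces of each facet is linear in its number of vertices. ∎

## 6. Proof of the lower bounds

We use the Chazelle–Rosenberg framework [9], in the form stated in [2]. Suppose that some queries have outputs $q_i$, each of size at least $Q$, and that any $\beta$ of these outputs share at most $\alpha$ points, for constants $\alpha$ and $\beta$. Then $S=\Omega(\sum|q_i|)$.

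Here $\kappa\ge2$ and $d\ge3\kappa-1$. For a polynomial $f$ of degree less than $\kappa$,
$$f(x)=y\iff y^2-2yf(x)+f(x)^2\le0.$$
The expression on the right is a linear combination of the $3\kappa$ monomials
$$y^2,\qquad yx^i\ \ (0\le i<\kappa),\qquad x^i\ \ (0\le i\le2\kappa-2).$$
One monomial is constant. So we may view the pairs $(x,y)$ as points of $\mathbb R^{3\kappa-1}$ and the polynomials as halfspaces. The coefficient of $y^2$ is also constant. So we may equally view the polynomials as points of $\mathbb R^{3\kappa-1}$ and the pairs as halfspaces. This lifting idea comes from Mustafa and Ray's lower bound for Mnets [19]. The grids below are of the kind used in [2]. In both cases we pad the input to $n$ points with points that lie in no query.

**(a)** Put $t=\lceil Q\rceil$ and $N=\lfloor n/((\kappa+1)t)\rfloor$. If $N=0$, the bound is trivial. Otherwise take the points $\{1,\dots,t\}\times\{0,\dots,\kappa N\}$. As queries take the integer polynomials $\sum_{i<\kappa}\alpha_ix^i$ with $0\le\alpha_i\le N/t^i$.

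There are at least $N^\kappa/t^{\kappa(\kappa-1)/2}$ queries. Each has exactly $t$ points, and any two share at most $\kappa-1$. Hence
$$S=\Omega\big(tN^\kappa/t^{\kappa(\kappa-1)/2}\big)=\Omega\big(n^\kappa/Q^{\kappa(\kappa+1)/2-1}\big).$$

**(b)** Put $N=\lfloor n^{1/\kappa}\rfloor$. As points take the $N^\kappa$ polynomials with coefficients in $\{0,\dots,N-1\}$. As queries take the integer pairs $(x,y)$ with $1\le x\le t$. By interpolation, any $\kappa$ distinct queries share at most one point.

For each $x$, the polynomials take at most $\kappa Nt^{\kappa-1}$ values. So the queries with output size at least
$$Q_t=\frac{N^{\kappa-1}}{2\kappa t^{\kappa-1}}$$
have total output size at least $tN^\kappa/2$. If $Q\le Q_t$, the framework gives $S\ge c_0tn$ for a constant $c_0>0$. Taking $t=\lfloor S/(c_0n)\rfloor+1$ therefore forces
$$Q>Q_t=\Omega\big(n^{1-1/\kappa}(n/S)^{\kappa-1}\big).\qquad∎$$
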